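\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, enumitem}

\title[Arithmetic groups of large rank]{Arithmetic groups of large rank are not profinitely solitary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\providecommand{\R}{\mathbb{R}}
\providecommand{\Z}{\mathbb{Z}}
\providecommand{\Ok}{\mathcal{O}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\begin{abstract}
We prove that no Chevalley group of large rank is profinitely solitary, whatever the type and the number field. The same holds for all lattices, uniform or not, in real Lie groups of type \(B\), \(C\), or \(D\) and large real rank. In each case, a finite index subgroup contains a finitely generated subgroup of infinite index with the same profinite completion. The proof uses neither unipotent elements nor the congruence subgroup property.
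\end{abstract}

\maketitle

\section{Introduction}

We call \(\Delta \le \Gamma\) a \emph{Grothendieck subgroup} if the induced map \(\widehat{\Delta} \to \widehat{\Gamma}\) of profinite completions is an isomorphism. A finitely generated residually finite group is \emph{profinitely solitary} if, among such groups, its abstract commensurability class can be read off from the commensurability class of its profinite completion. The aim of this article is to show that for the classical arithmetic groups, solitude always fails once the rank is large, and that Grothendieck subgroups are responsible.

\begin{theorem} \label{thm:main}
There is a constant \(r_0\) with the following property. Let \(\mathbf{G}\) be a simply-connected absolutely almost simple group over a number field \(k\) which has type \(B\), \(C\), or \(D\), or is \(\mathbf{SL}_n\), or is the special unitary group of a hermitian form over a quadratic extension of \(k\). Suppose that
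\begin{enumerate}[label=(\roman*)]
\item \label{item:isotropic} \(\operatorname{rank}_k \mathbf{G} \ge r_0\), or
\item \label{item:real} \(\operatorname{rank}_{k_v} \mathbf{G} \ge r_0\) for some real place \(v\) of \(k\).
\end{enumerate}
Then every arithmetic subgroup of \(\mathbf{G}\) has a finite index subgroup that contains a finitely generated Grothendieck subgroup of infinite index. No arithmetic subgroup of \(\mathbf{G}\) is profinitely solitary.
\end{theorem}

Whether higher rank arithmetic groups can have proper finitely generated Grothendieck subgroups is a problem of Platonov and Tavgen'~\cite{PT}. Building on Spitler's thesis~\cite{Spitler}, Kammeyer and Spitler~\cite{KS} gave a list of Chevalley groups for which such subgroups are the only possible obstruction to solitude. Over locally determined fields, their list includes all types of large rank if the field is totally imaginary, type \(C_n\) if it has one real place, and type \(A_{2n}\) in general. Baumann and Kammeyer~\cite{BK} extended this analysis to non-split groups. They record that the problem of Platonov and Tavgen' had not been decided for any arithmetic group with the congruence subgroup property. Theorem~\ref{thm:main} shows that in large rank, every group on the list of~\cite{KS} falls on the non-solitary side.

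The classical Grothendieck subgroups~\citelist{\cite{PT}, \cite{BL}, \cite{BG}} lie in direct products or in hyperbolic groups with large quotients. Higher rank lattices have no such quotients. The published failures of profinite rigidity among them compare one lattice with another, see for instance~\citelist{\cite{KS}, \cite{WB}}. Our subgroups have infinite covolume instead.

\medskip
Theorem~\ref{thm:main} is deduced from a statement about unitary groups, for which we fix some notation. Let \(\Ok\) be the ring of integers of \(k\) and let \(v_0\) be an infinite place. Let \(E\) be \(k\), a quadratic \'etale \(k\)-algebra, or a quaternion division algebra over \(k\), with its standard involution. By a \emph{space} we mean a free \(E\)-module with a nondegenerate hermitian or skew-hermitian form. A quadratic \(\Ok\)-lattice \(\Lambda\) of rank \(16t\) is \emph{standard} if either
\begin{enumerate}[label=(\alph*)]
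\item it is a sum of hyperbolic planes, or
\item it is a sum of hyperbolic planes at every finite place, \(v_0\) is real, and \(\Lambda\) has signature \((8t,8t)\) at \(v_0\) and is positive definite at the other real places.
\end{enumerate}

\begin{theorem} \label{thm:unitary}
There are absolute constants \(t\) and \(m\) such that the following holds. Let \(\Lambda\) be standard of rank \(16t\). Let \(V_0\) and \(V_1\) be spaces of the same kind with \(1 \le \dim_k V_1 \le 4\), and let \(L_i \subset V_i\) be full \(\Ok\)-lattices. Put
\[ V = (V_1 \otimes_\Ok \Lambda^m) \perp V_0, \qquad L = (L_1 \otimes_\Ok \Lambda^m) \oplus L_0, \]
and let \(\Gamma\) be the group of isometries of \(V\) that preserve \(L\) and have reduced norm \(\pm 1\). Then \(\Gamma\) has a finitely generated Grothendieck subgroup of infinite index.
\end{theorem}

The two most prominent special cases of Theorem~\ref{thm:main} are as follows.

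\begin{theorem} \label{thm:cases}
No Chevalley group of rank at least \(r_0\) over the ring of integers of a number field is profinitely solitary. No lattice in a connected linear absolutely simple real Lie group of type \(B\), \(C\), or \(D\) and real rank at least \(r_0\) is profinitely solitary.
\end{theorem}

\noindent \textbf{Examples.} For large \(n\), the groups
\[ \operatorname{Sp}_{2n}(\Z), \quad \operatorname{Sp}_{2n}(\Z[\sqrt[3]{2}]), \quad \operatorname{SL}_n(\Z[i]) \]
have finitely generated Grothendieck subgroups of infinite index. So does a finite index subgroup of the cocompact lattice
\[ \operatorname{SO}\bigl(x_1^2 + \dots + x_n^2 - \sqrt{2}\,(y_1^2 + \dots + y_n^2);\ \Z[\sqrt{2}]\bigr) \le \operatorname{SO}(n,n). \]

\medskip
The constant \(r_0\) is very large and we do not compute it. Our method says nothing about small rank or the exceptional types, and we do not claim that our subgroups are finitely presented.

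Let us describe the idea. We place many copies of one hyperbolic group \(H\) in \(\Gamma\) by means of reflections and glue them to a compact complex \(X\) that has the same finite quotients as \(\Gamma\). The gluing maps are twisted by centralizing elements, as in bending. The group \(H\) comes from a Rips construction, so it has a finitely generated normal Grothendieck subgroup \(N\). Replacing each copy of \(H\) by \(N\) gives a complex \(Y\) that still has the same finite quotients. But in \(Y\), the gluing loci can be moved far apart. Then short geodesics in \(Y\) only see an Anosov group, and a local-to-global principle shows that \(\pi_1 Y\) does not surject onto \(\Gamma\).

Section~\ref{section:squares} constructs \(H\), and Section~\ref{section:amalgams} writes \(\Gamma\) as an amalgam of three centralizers. The complexes \(X\) and \(Y\) are built in Section~\ref{section:complexes}. Section~\ref{section:unitary} proves Theorem~\ref{thm:unitary}, and Section~\ref{section:main} proves Theorems~\ref{thm:main} and~\ref{thm:cases}.

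\section{Square complexes over groups without finite quotients} \label{section:squares}

Let \(Q_0\) be Higman's four generator group. It has no nontrivial finite quotient and contains a nonabelian free group. We fix a recursive family \(g_{a,\nu} \in Q_0\), with \(a, \nu \in \mathbb{N}\), that freely generates a free subgroup.

A \emph{pattern} is a finite simple graph without isolated vertices, together with the following labels. Each vertex has a \emph{type} in \(\{1, \dots, 6\}\), and adjacent vertices have different types. Each half-edge has a \emph{number}, and half-edges at vertices of the same type have different numbers. Given embeddings \(\theta_1, \dots, \theta_6 \colon Q_0 \to Q\), a \emph{realization} of a pattern consists of an element \(g_\nu \in Q_0\) for each number \(\nu\) and a parametrized coset
\[ q_v \colon Q_0 \to Q, \qquad q_v(y) = q_v(1)\,\theta_j(y), \]
for each vertex \(v\) of type \(j\). We require \(q_v(g_\nu) = q_{v'}(g_{\nu'})\) whenever \(v\) and \(v'\) are joined by an edge with numbers \(\nu\) and \(\nu'\).

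\begin{proposition} \label{prop:patterns}
There are a finitely presented acyclic group \(Q\) without nontrivial finite quotients and embeddings \(\theta_1, \dots, \theta_6 \colon Q_0 \to Q\) with the following property. For each finite set \(B \subset Q\) containing \(1\), there is a finite set \(B' \subset Q_0\) such that for each finite set \(B'' \subset Q_0\), every pattern has a realization satisfying:
\begin{enumerate}[label=(\roman*)]
\item \(g_\nu^{-1} g_{\nu'} \notin B''\) for \(\nu \neq \nu'\).
\item \label{item:separation} Suppose \(q_v(y) \beta = q_{v'}(y')\) with \(\beta \in B\). If \(v = v'\), then \(y^{-1}y' \in B'\). If \(v \neq v'\), then \(v\) and \(v'\) are joined by an edge, say with numbers \(\nu\) and \(\nu'\), and \(y \in g_\nu B'\) and \(y' \in g_{\nu'} B'\). If moreover \(\beta = 1\), then \(y = g_\nu\) and \(y' = g_{\nu'}\).
\end{enumerate}
\end{proposition}

\begin{proof}
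Enumerate all patterns so that each occurs infinitely often. Let \(F_a\) be free on the edges of the \(a\)-th pattern and put \(F = \ast_a F_a\). Let \(A_j \le F\) be generated by all \(z^{-1}z'\) where \(z\) and \(z'\) share a vertex of type \(j\). Sending \(z^{-1}z'\) to \(g_{a,\nu}^{-1} g_{a,\nu'}\), where \(\nu\) and \(\nu'\) are the numbers at the shared vertex, embeds \(A_j\) in \(Q_0\). Let \(Q_\infty\) be the amalgam of \(F\) with six copies \(Q_j = \theta_j(Q_0)\) along the groups \(A_j\). It is recursively presented, so it embeds in a finitely presented group by Higman's theorem~\cite{Higman}. By Bridson~\cite{Bridson}, every finitely presented group embeds in a finitely presented acyclic group without nontrivial finite quotients. This gives \(Q\).

We realize the \(a\)-th pattern by \(g_\nu = g_{a,\nu}\) and \(q_v(y) = z\,\theta_j(g_\nu^{-1} y)\), where \(z\) is any edge at \(v\) and \(\nu\) is its number there. Condition (i) holds for all large \(a\).

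The reduced words in \(zA_j\) have the form \(z_1 z_2^{-1} z_3 \cdots\), where \(z_1\) is an edge at \(v\), and \(z_{2i}\) and \(z_{2i+1}\) are distinct edges sharing a vertex of type \(j\). Patterns are simple graphs. Hence the cosets \(zA_j\) and \(z'A_{j'}\) of two distinct vertices are disjoint unless the vertices are adjacent, and \(A_j \cap A_{j'} = 1\) for \(j \neq j'\). The normal form theorem for amalgams now gives \(Q_j \cap Q_{j'} = 1\) for \(j \ne j'\), and it gives \(Q_j f Q_{j'} \cap F = A_j f A_{j'}\) for all \(f \in F\) and all \(j, j'\).

For each \(\beta \in B\) and each \(j, j'\), pick an element of \(Q_j \beta Q_{j'} \cap F\) if there is one. Take \(a\) so large that none of these elements involves a letter from \(F_a\). In the situation of~\ref{item:separation}, let \(z\) and \(z'\) be edges at \(v\) and \(v'\). Then \(z^{-1}z' \in A_j f A_{j'}\) for one of the chosen elements \(f\). The retraction \(F \to F_a\) kills \(f\) and preserves \(A_j\) and \(A_{j'}\), so \(zA_j\) meets \(z'A_{j'}\). Thus either \(v = v'\) and \(\beta = \theta_j(y^{-1}y')\), or the vertices are adjacent and
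\[ \beta = \theta_j(g_\nu^{-1}y)^{-1}\, \theta_{j'}(g_{\nu'}^{-1}y'). \]
Each \(\beta\) has at most one such factorization for given \(j\) and \(j'\). We let \(B'\) consist of the finitely many elements of \(Q_0\) that occur in this way.
\end{proof}

Consider a finite set of \emph{colors}, some pairs of which are declared to \emph{commute}, and let \(W\) be the associated right-angled Coxeter group. A \emph{colored complex} is a square complex with simplicial \(1\)-skeleton and colored edges in which opposite sides of squares have the same color and
\begin{enumerate}[label=(C\arabic*)]
\item \label{item:c1} the edges at a vertex have distinct colors,
\item \label{item:c2} two edges at a vertex span a square if and only if their colors commute.
\end{enumerate}
In a colored complex, swapping commuting letters and cancelling equal letters are realized by homotopies of edge paths. So every path with color word \(w\) is homotopic to a path with any prescribed reduced word for \(w\). In particular, the fundamental group of a compact colored complex is a quasiconvex subgroup of \(W\).

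\begin{proposition} \label{prop:block}
There is a compact based colored complex \(C\) with torsion-free hyperbolic fundamental group \(H\), and an epimorphism \(\pi \colon H \to Q\) with finitely generated kernel \(N\). Moreover, there are a finite based graph \(C^*\), an epimorphism \(\pi^* \colon \pi_1 C^* \to Q_0\), and six based embeddings of \(C^*\) in \(C\), called \emph{nodes}, such that:
\begin{enumerate}[label=(\roman*)]
\item The nodes meet only in the base vertex, and \(\pi\) restricts to \(\theta_j \circ \pi^*\) on the \(j\)-th node.
\item \label{item:private} The edges of the nodes have pairwise distinct colors, and no two of these colors commute.
\item \label{item:full} If an edge has a vertex in a node and has a color of that node, then it lies in the node.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Wise's pentagon version~\cite{Wise} of the Rips construction. Present \(Q\) by \(l\) nontrivial reduced relators on generators \(x_1, \dots, x_s\), among which are the images of the four generators of \(Q_0\) under the six maps \(\theta_j\). Add generators \(a_1, \dots, a_K\) with \((K-1)^2 \ge 5(2sK + l)\).

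For each relator of \(Q\) and each word \(x_i^{\pm 1} a_\kappa x_i^{\mp 1}\), attach a pentagon to the rose on all generators. All sides have the same large even length. Each side begins and ends with a letter \(a_\kappa\) with \(\kappa \neq 1\) and is filled up with letters \(a_1\), except that one side also contains the given word between two letters \(a_1\). By the choice of \(K\), we can arrange that the two-letter words read at the corners of the pentagons are all distinct. In the resulting group, the \(a_\kappa\) generate a normal subgroup with quotient \(Q\).

Make each pentagon regular, hyperbolic, and right-angled. In the link of the vertex, the right angles form a simple bipartite graph. Every other turn has angle \(\pi\) and joins two distinct directions that are not joined by a right angle. So the complex is locally CAT\((-1)\). Cutting each pentagon into five square grids gives a nonpositively curved square complex. No square has two sides labelled by letters \(x_i\), so the rose on the \(x_i\) is locally convex.

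By Agol's theorem~\cite{Agol} and~\cite{HW}, some finite cover is C-special. This means in particular that it is a colored complex with hyperplanes as colors and crossing as commutation, and the same holds for all further covers. Also, quasiconvex subgroups are separable. Choose a finite cover \(C^*\) of the four-petal rose such that all six copies of \(C^*\) lift to this cover at the base vertex. Their wedge \(\Theta\) maps to it by a local isometry. So \(H_0 = \pi_1 \Theta\) acts cocompactly on a convex tree \(\widetilde{\Theta}\) in the universal cover. Distinct edges of \(\widetilde{\Theta}\) are dual to distinct hyperplanes that do not cross, and an edge leaving \(\widetilde{\Theta}\) is dual to a hyperplane that misses \(\widetilde{\Theta}\).

Choose lifts of the edges of \(\Theta\) and of the edges leaving \(\Theta\). Let \(\Sigma\) be the set of deck transformations that move the hyperplane of a chosen edge onto the hyperplane of a different chosen edge in \(\widetilde{\Theta}\), or, if both edges are in \(\widetilde{\Theta}\), to one that crosses it. Then \(\Sigma\) is a finite union of double cosets of hyperplane stabilizers and is disjoint from \(H_0\). By Minasyan~\cite{Minasyan}, products of quasiconvex subgroups are closed in the profinite topology. So there is a normal finite index subgroup \(H_1\) disjoint from \(H_0 \Sigma\), and then \(H = H_0 H_1\) is disjoint from \(\Sigma\). By separability of \(H_0\), we can shrink \(H_1\) so that \(\Theta\) embeds in the corresponding cover \(C\). This gives~\ref{item:private} and~\ref{item:full}. Finally, \(Q\) and \(Q_0\) have no proper finite index subgroups, so \(\pi\) and \(\pi^*\) are onto, and \(N\) has finite index in the finitely generated kernel above.
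\end{proof}

A color of \(C\) that does not occur in a node is called \emph{private}. Since \(Q_0\) has no finite quotients, \(\ker \pi^*\) is profinitely dense in \(\pi_1 C^*\). Moreover, we have
\begin{equation} \label{eq:bg} \widehat{N} \xrightarrow{\ \cong\ } \widehat{H}. \end{equation}
Indeed, this holds for every finitely generated normal subgroup of a finitely generated group whose quotient is finitely presented, has no nontrivial finite quotient, and has trivial \(H_2\)~\cite{BG}.

\section{Unitary groups as amalgams} \label{section:amalgams}

We use the notation of Theorem~\ref{thm:unitary}. Write \(b\) for the bilinear form of \(\Lambda^m\), so that \(b\) is even and unimodular, and let \(\Lambda_1, \dots, \Lambda_m\) be the summands. We need the following local-global principle~\cite{Hsia}. A nondegenerate quadratic \(\Ok\)-lattice represents another one if it does so at all places, the difference of the ranks is at least three, and the orthogonal complement is isotropic at some infinite place.

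For \(i = 1, 2, 3\), let \(Z_i \le \Gamma\) be the subgroup fixing \(V_1 \otimes \Lambda_i\) pointwise. The groups \(Z_i\) and \(Z_i \cap Z_j\) are arithmetic, hence finitely presented.

\begin{proposition} \label{prop:amalgam}
If \(m\) is larger than an absolute constant, then \(\Gamma\) is the free product of \(Z_1\), \(Z_2\), and \(Z_3\) amalgamated along their pairwise intersections.
\end{proposition}

\begin{proof}
The argument is of a kind familiar from homological stability~\cite{RWW}. A \emph{frame} is an \(E\)-linear isometric embedding \(\varphi \colon V_1 \otimes \Lambda \to V\) such that \(L\) is the direct sum of \(\varphi(L_1 \otimes \Lambda)\) and a lattice orthogonal to it. For every isometric embedding \(\phi \colon \Lambda \to \Lambda^m\), the map \(1 \otimes \phi\) is a frame because \(\Lambda\) is unimodular.

We claim that for any eight frames, there is a frame orthogonal to all of them. Orthogonality of \(V_1 \otimes x\) to their images imposes at most \(2^{13}t\) linear conditions on \(x\). So it holds on the orthogonal complement \(\Lambda'\) of a nondegenerate sublattice of \(\Lambda^m\) of rank at most \(c = 2^{14}t\). At a finite place, any \(c\) vectors in a sum of hyperbolic planes lie in a sum of \(c\) hyperbolic planes, so \(\Lambda'\) contains \(8tm - c\) of them. At a real place, each index of inertia drops by at most \(c\). Hence for large \(m\), the local-global principle embeds \(\Lambda\) in \(\Lambda'\), which proves the claim.

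Consider the simplicial complex whose vertices are pairs of a label in \(\{1,2,3\}\) and a frame, and whose simplices consist of orthogonal frames with distinct labels. Two orthogonal frames are swapped by an involution in \(\Gamma\) that fixes their common orthogonal complement. Given two triangles, the claim provides a third one orthogonal to both. So \(\Gamma\) is transitive on triangles.

By the claim, the complex is connected and so are the links of its vertices. Hence every loop is homotopic to one that only uses the labels \(1\) and \(2\). A subpath \(x_0 x_1 x_2 x_3 x_4\) of such a loop lies in the link of a vertex \(w\) with label \(3\). This link also contains a path of length two from \(x_0\) to \(x_4\), so the loop can be shortened. Loops of length four lie in a link. Thus the complex is simply-connected and has a triangle as strict fundamental domain. The proposition follows from~\cite[Corollary~II.12.21]{BH}.
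\end{proof}

\section{Two complexes with the finite quotients of \(\Gamma\)} \label{section:complexes}

\subsection*{Sheets and ties}
Triangulate the torus with vertex set \((\Z/M)^2\) by the edges in the directions \(\pm(1,0)\), \(\pm(0,1)\), and \(\pm(1,1)\). Here \(M\) is large compared with the constant \(\ell_0\) below. Place a copy of \(C\), called a \emph{sheet}, at each vertex, and let its six nodes correspond to the six directions. Each sheet has its own colors, except that for each edge of the torus, we identify the colors of the two nodes at its ends by means of \(C^*\).

Fix finitely many nonconstant based edge loops that generate \(N\). A \emph{tie} is a pair of a sheet \(p\) and one of these loops \(n\), with color word \(r_1 \cdots r_\ell\) say. Let \(D\) be an integer exceeding \(50\ell\) for all these loops. Assign an integer \(\alpha \in \{1, \dots, A\}\) to each tie so that distinct ties within distance \(10D\) receive distinct integers. We can do this with \(A\) independent of \(M\). The \emph{polygon} of the tie is the boundary of
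\[ p + [0, a] \times [0, a'], \qquad a = 10D\alpha, \quad a' = 10D(A + 1 - \alpha), \]
where we cut off the corners \((a,0)\) and \((0,a')\) by a diagonal edge. It is an induced cycle through \(p\). Let \(\ell_0\) exceed the diameters of all these polygons by at least \(10\).

On the upper side of the polygon, within distance \(D\) of \(p + (a,a')\), we mark \(\ell\) \emph{stretches} of six consecutive sheets. They are numbered in the order in which the polygon is traversed and are at least ten steps apart from each other and from the corners.

A \emph{cell} is an edge, a triangle, a polygon of a tie, or one of the two coordinate circles of the torus. Our choices have the following consequence.
\begin{enumerate}[label=(S)]
\item \label{item:sparse} If a cell comes within distance \(1\) of \(p\), and within distance \(2\) of a stretch of a tie at \(p\) or of the vertical segment of length \(\ell_0\) above that stretch, then it is the polygon of this tie.
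\end{enumerate}
Indeed, such a cell must be a polygon whose two side lengths exceed \(a - 10D\) and \(a' - 10D\). So it has the same integer \(\alpha\), and then its base point is within distance \(10D\) of \(p\).

We call two distinct colors \emph{coupled} if they occur in sheets of a common cell, unless
\begin{itemize}
\item they commute in a common sheet, or
\item one is the letter \(r_i\) of a tie and the other one is a color of a sheet in the \(i\)-th stretch of that tie.
\end{itemize}
From now on, distinct colors are said to commute if they are not coupled. On each sheet, this agrees with the previous notion. Nothing so far depends on \(k\) or \(V\).

\subsection*{Reflections}
Choose \(\lambda \in 2\Ok\) that is real and larger than \(2\) at \(v_0\). In case (a), we take a rational integer. In case (b), we require \(\lambda\) to be negative and very close to zero at all other real places. Let \(\mathsf{A}\) be the matrix indexed by the colors that has diagonal entries \(2\), entries \(-\lambda\) at coupled pairs, and zeros otherwise. Avoiding finitely many values of \(\lambda\), we ensure that all principal minors of \(\mathsf{A}\) are nonzero.

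Take pairwise orthogonal vectors \(e_{ss'}\) for the unordered coupled pairs and \(e_s\) for the colors, with
\[ b(e_{ss'}, e_{ss'}) = -\lambda, \qquad b(e_s, e_s) = 2 + d_s \lambda, \]
where \(d_s\) is the number of colors coupled with \(s\). The \emph{roots} \(x_s = e_s + \sum_{s'} e_{ss'}\) have Gram matrix \(\mathsf{A}\). By the local-global principle, there is an absolute constant \(t\) such that \(\Lambda\) contains any subfamily of these orthogonal vectors. So we may distribute them over \(\Lambda_1, \dots, \Lambda_4\) as we wish.

Choose three \emph{base triangles} \(\tau_1, \tau_2, \tau_3\) in the torus that are joined by straight galleries forming an equilateral triangle of side length at least \(100\ell_0\). We keep these galleries at distance \(100\ell_0\) from the coordinate circles. If a vector occurs in a root of some sheet of these galleries, pick one such sheet and put the vector in \(\Lambda_i\), where \(\tau_i\) is a nearest base triangle. All other vectors go to \(\Lambda_4\).

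Let \(\rho(s) \in \Gamma\) be the tensor product of the identity of \(V_1\) with the reflection in \(x_s\), extended by the identity on \(V_0\). This defines a homomorphism \(\rho \colon W \to \Gamma\). We say that \(z \in \Gamma\) \emph{centralizes} a sheet if it commutes with \(\rho(s)\) for all colors \(s\) of the sheet. A \emph{gallery} is a sequence of triangles in which consecutive ones share an edge.

\begin{proposition} \label{prop:galleries}
The group \(Z_i\) centralizes the sheets of \(\tau_i\), and \(Z_i \cap Z_j\) centralizes the sheets of the gallery from \(\tau_i\) to \(\tau_j\). For each letter \(r_i\) of a tie, there is an index \(j\) such that \(\rho(r_i) \in Z_j\) and \(\rho(r_i)\) centralizes the sheets of a gallery from the middle edge of the \(i\)-th stretch to \(\tau_j\).
\end{proposition}

\begin{proof}
Away from the coordinate circles, the sheets whose roots involve a given vector are within distance \(\ell_0\) of each other. So the roots of \(\tau_i\) lie in \(\Lambda_i\), and those of the gallery from \(\tau_i\) to \(\tau_j\) lie in \(\Lambda_i \oplus \Lambda_j\). This gives the first statement. For the same reason, the root of \(r_i\) is orthogonal to some \(\Lambda_j\) for which \(\tau_j\) has distance at least \(10\ell_0\) from the sheet \(p\) of the tie.

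A sheet is centralized by \(\rho(r_i)\) unless it carries a color coupled with \(r_i\). All such sheets lie within distance \(\ell_0\) of \(p\), or next to a coordinate circle that passes within distance \(1\) of \(p\). By~\ref{item:sparse}, the vertical gallery going up from the middle edge of the stretch leaves the \(\ell_0\)-neighborhood of \(p\) without meeting any of them. From there, we continue to \(\tau_j\), going around this neighborhood and avoiding those circles.
\end{proof}

Finally, let \(g\) be the product of the reflections in two vectors of \(\Lambda\) with Gram matrix \(\left(\begin{smallmatrix} 2 & -\lambda \\ -\lambda & 2 \end{smallmatrix}\right)\). Let \(u \in \Gamma\) act by \(1 \otimes g\) on both \(V_1 \otimes \Lambda_5\) and \(V_1 \otimes \Lambda_6\) and trivially on the complement. It has infinite order, lies in \(Z_1\), and centralizes all sheets.

\subsection*{The complex \(X\)}
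On the polygon of a tie, we label the middle edge of the \(i\)-th stretch by \(\rho(r_i)\). We label all other edges by powers of \(u\) whose exponents add up to zero. We choose these exponents nonzero and with pairwise distinct absolute values across all polygons.

Next we choose finite symmetric sets \(S_i \subset Z_i\) containing \(1\) such that \(Z_i\) is presented on \(S_i\) by all valid relations \(z z' z'' = 1\). We enlarge them so that \(S_i \cap S_j\) generates \(Z_i \cap Z_j\), so that \(S_1\) contains the powers of \(u\) just chosen, and so that \(S_j\) contains the reflections assigned to \(j\) in Proposition~\ref{prop:galleries}. We say that each \(z \in S_i\) is \emph{carried} by \(\tau_i\). In addition, elements of \(S_i \cap S_j\) are carried by the gallery from \(\tau_i\) to \(\tau_j\), the reflections are carried by their galleries from Proposition~\ref{prop:galleries}, and \(1\) and the chosen powers of \(u\), together with their inverses, are carried by all triangles.

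A \emph{site} is an oriented edge of a triangle together with an element \(z\) carried by this triangle, called its \emph{twist}. We identify it with the reversed edge with twist \(z^{-1}\). The \emph{corners} are the following cycles of sites:
\begin{itemize}
\item three sites around a triangle whose twists have product \(1\) and centralize the three sheets,
\item the two coordinate circles with trivial twists,
\item the polygons of the ties with the labels above.
\end{itemize}
Two sites with a common sheet lie in at most one corner. For triangles, two sites determine the third. For the polygons, this follows from the choice of exponents.

Let \(X\) be obtained from the disjoint union of the sheets as follows. For each site, attach a cylinder \(C^* \times [0,1]\) to the two nodes of its edge. The edges in the direction of \([0,1]\) are called \emph{crossings}. For each corner, attach a disc along the loop formed by the crossings at the base vertices. For a tie \((p,n)\), this loop is first composed with \(n^{-1}\) in the sheet \(p\).

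Assign the matrix \(\rho(s)\) to each edge of color \(s\), and assign the twist to each crossing. The product along the boundary of every \(2\)-cell is \(1\). So we obtain a holonomy \(\hol(\gamma) \in \Gamma\) for edge paths \(\gamma\) and a homomorphism \(\hol \colon \pi_1 X \to \Gamma\).

\begin{proposition} \label{prop:x}
The map \(\hol\) is onto and induces an isomorphism \(\widehat{\pi_1 X} \cong \widehat{\Gamma}\).
\end{proposition}

\begin{proof}
The crossings at base vertices with trivial twist, together with their corners, form a torus with two discs attached along generating circles. This subcomplex is simply-connected, and we collapse it. Then \(\pi_1 X\) is generated by the copies of \(H\) and one element for each site. In a triangle carrying \(z\), the corners with twists \(z\), \(1\), \(z^{-1}\) show that all six oriented edges with twist \(z\) give the same element. So this element is constant along galleries carrying \(z\).

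The corners over \(\tau_i\) define homomorphisms \(Z_i \to \pi_1 X\), and these agree on the groups \(Z_i \cap Z_j\). By Proposition~\ref{prop:amalgam}, they extend to a section \(\varsigma \colon \Gamma \to \pi_1 X\) of \(\hol\), and each site with twist \(z\) gives the element \(\varsigma(z)\).

The corner of a tie \((p,n)\) says that \(n = \varsigma(\hol(n))\). Hence in each sheet, the identity and \(\varsigma \circ \hol\) agree on \(N\). As \(N\) is profinitely dense in \(H\), they agree on \(H\) in every finite quotient of \(\pi_1 X\). So every such quotient factors through \(\hol\).
\end{proof}

\subsection*{The complex \(Y\)}
The complex \(X\) determines a pattern. Its vertices are the ends of the sites, and the type of an end is its direction. Its edges are the passages of corners through sheets. We number the pairs consisting of a corner and one of its sites, and give this number to the half-edges at both ends of the site. The two ends have different types, so this is indeed a pattern. Fix a realization as in Proposition~\ref{prop:patterns}.

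Replace each sheet by the cover \(\overline{C}\) of \(C\) with group \(N\). Its vertices over the base vertex are identified with \(Q\), a loop \(h\) acting by right multiplication with \(\pi(h)\). The components of the preimage of the \(j\)-th node correspond to the cosets of \(\theta_j(Q_0)\). Each is a copy of the cover \(\overline{C}{}^*\) of \(C^*\) with group \(\ker \pi^*\). For each site with ends \(v\) and \(v'\), attach \(\overline{C}{}^* \times [0,1]\) to the components given by \(q_v\) and \(q_{v'}\), joining \(q_v(y)\) to \(q_{v'}(y)\). We keep the words sheet and site for these pieces.

By the definition of a realization, the crossings of a corner at the points \(q_v(g_\nu)\) form a closed loop. The loop \(n\) of a tie lifts to a closed loop at any point since \(n \in N\). So each disc of \(X\) has a distinguished lift, which we attach. The result is a connected locally finite complex \(Y\) with a map to \(X\). By Proposition~\ref{prop:patterns}\,\ref{item:separation}, two distinct sites in a sheet of \(Y\) are disjoint or meet in a single vertex, which belongs to a corner containing both. The group \(\pi_1 Y\) is generated by the copies of \(N\) and one loop for each site, so it is finitely generated.

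\begin{proposition} \label{prop:y}
The group \(\Delta = \hol(\pi_1 Y)\) is a finitely generated Grothendieck subgroup of \(\Gamma\).
\end{proposition}

\begin{proof}
By~\eqref{eq:bg}, pulling back is an equivalence from finite covers of \(C\) to finite covers of \(\overline{C}\). Since \(\ker \pi^*\) is profinitely dense, pulling back finite covers from \(C^*\) to \(\overline{C}{}^*\) is fully faithful. So a finite cover of \(Y\) descends uniquely on each sheet, and its gluing maps descend uniquely on each site. The discs of \(X\) and \(Y\) correspond bijectively and impose the same monodromy conditions. Hence \(X\) and \(Y\) have equivalent categories of finite covers. With Proposition~\ref{prop:x}, the composition
\[ \widehat{\pi_1 Y} \longrightarrow \widehat{\Delta} \longrightarrow \widehat{\Gamma} \]
is an isomorphism. The first map is onto, so both are isomorphisms.
\end{proof}

\section{Proof of Theorem~\ref{thm:unitary}} \label{section:unitary}

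It remains to choose the realization so that \(\Delta \neq \Gamma\). A \emph{cluster} \(\mathfrak{c}\) is a site with its two sheets, or a corner with its disc, sites, and sheets. It defines subcomplexes \(X_\mathfrak{c} \subset X\) and \(Y_\mathfrak{c} \subset Y\).

\begin{proposition} \label{prop:deep}
For every \(R\), there is a realization for which each edge path of length at most \(R\) in \(Y\) lies in some \(Y_\mathfrak{c}\).
\end{proposition}

\begin{proof}
Fix a spanning tree of \(C^*\). Following its lifts to a base vertex, we assign a coordinate \(y \in Q_0\) to each crossing. Let \(B\) consist of the elements \(\pi(h)\) for all loops \(h\) whose length is at most \(R\) plus twice the diameter of the tree. Let \(B'\) be given by Proposition~\ref{prop:patterns}, assumed symmetric and containing \(1\), and put \(B'' = (B')^{R+2}\).

Consider two successive crossings of the path. By Proposition~\ref{prop:patterns}\,\ref{item:separation}, there are two possibilities. Either they belong to the same site and their coordinates differ by an element of \(B'\). Or they belong to two sites of a corner and their coordinates differ from those of the corner by elements of \(B'\). The coordinates of two different corners on a site do not differ by an element of \(B''\). So only one corner can occur.
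\end{proof}

We now turn the clusters into colored complexes \(X'_\mathfrak{c}\) and \(Y'_\mathfrak{c}\). If \(\mathfrak{c}\) does not come from a tie, we collapse each cylinder onto its node and the disc, if any, to a point. If \(\mathfrak{c}\) comes from a tie \((p,n)\), we proceed in three steps.
\begin{enumerate}
\item We collapse all cylinders other than those over the middle edges of the stretches.
\item Let \(\Theta_i\) be the union of the sheets of the \(i\)-th stretch, glued along their nodes. We enlarge the stretch to \(\Theta_i \times [0,1]\), with its first three sheets at height \(0\), its last three at height \(1\), and the remaining cylinder in between. The edges in the direction of \([0,1]\) get the color \(r_i\) and are called \emph{rungs}.
\item The boundary of the disc now consists of \(n\) and an arc of rungs with color word \(r_1 \cdots r_\ell\). We collapse the disc by identifying this arc with \(n\).
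\end{enumerate}
Each of these operations is a homotopy equivalence that sends edges to edges or points. It has a homotopy inverse that sends edges to edge paths of bounded length, and the composition moves vertices along paths of bounded length. The bounds do not depend on the realization.

\begin{proposition} \label{prop:models}
The complexes \(X'_\mathfrak{c}\) and \(Y'_\mathfrak{c}\) are colored, and \(\pi_1 X'_\mathfrak{c}\) is hyperbolic.
\end{proposition}

\begin{proof}
We verify \ref{item:c1} and \ref{item:c2} for \(X'_\mathfrak{c}\). The same argument applies to \(Y'_\mathfrak{c}\) with sites in place of nodes. We regard the copies of a sheet at heights \(0\) and \(1\) as different sheets. Since the cycles are induced, two sheets with a common color are disjoint or meet precisely in a common node.

Two edges of the same color at a vertex that lie in sheets thus lie in one sheet, by Proposition~\ref{prop:block}\,\ref{item:full}, and so they are equal. A rung at a base vertex is an edge of the sheet \(p\). At any other vertex of \(\Theta_i \times [0,1]\), all sheets present belong to the stretch or are next to it, so they do not carry the color \(r_i\). This proves \ref{item:c1}.

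Suppose the colors of two edges at a vertex commute. If they commute in a common sheet, one of them is private. So this sheet is present at the vertex, contains both edges, and contains the square. Otherwise, \ref{item:sparse} shows that \(\mathfrak{c}\) comes from a tie and the colors are \(r_i\) and a color of \(\Theta_i\). The second edge lies in \(\Theta_i \times [0,1]\) or in a sheet next to the stretch. Such a sheet meets edges of color \(r_i\) only in its common node with the stretch. So by Proposition~\ref{prop:block}\,\ref{item:full}, the second edge lies in \(\Theta_i \times [0,1]\) in either case, and it spans a square with the rung. This proves \ref{item:c2}.

A finite dimensional CAT\((0)\) cube complex is hyperbolic if and only if the shorter sides of its isometrically embedded square grids are bounded~\cite{Genevois}. So consider a grid in the universal cover of \(X'_\mathfrak{c}\) with reduced horizontal word \(w\) and reduced vertical word \(w'\). Let \(\delta \ge 2\) be such a bound for \(C\), and assume \(|w|, |w'| > 10\delta\). Our main observation is the following.
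\begin{enumerate}[label=(\(\ast\))]
\item \label{item:star} No nonempty block of consecutive rows lies in one sheet and has both boundary lines in nodes of this sheet.
\end{enumerate}
Indeed, each color occurs only once in the nodes, so the two boundary lines would be the same path in \(C\). The vertical side of the block would then be a nontrivial loop whose colors commute with those of \(w\). Its powers have arbitrarily long reduced words and span grids with \(w\) in the universal cover of \(C\). This contradicts \(|w| > \delta\).

Suppose first that no square of the grid contains a rung together with a color of its stretch. Then every square lies in a sheet. Colors of nodes do not commute in sheets, so we may assume that all colors of \(w'\) are private. Hence each row lies in a single sheet, and if adjacent rows lie in different sheets, the line between them lies in a node. By \ref{item:star}, this happens at most once. So half of the grid lies in one sheet, which is impossible. This argument only needs both sides to be longer than \(2\delta\).

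Otherwise we may assume that \(w'\) contains \(r_i\) and \(w\) contains a color of \(\Theta_i\). All other colors of \(w'\) commute with the latter, so they belong to sheets in or next to the stretch. The colors of \(w\) commute with these and with \(r_i\), so they all belong to \(\Theta_i\). If \(r_i\) occurs only once in \(w'\), the previous paragraph applies to the larger part of the grid. If it occurs twice, some color between two successive occurrences does not commute with \(r_i\). This is a private color of a sheet next to the stretch. Then all colors of \(w\) belong to the node between this sheet and the stretch, and the maximal block of rows in this sheet contradicts \ref{item:star}.
\end{proof}

We view \(\Gamma\) as a group of automorphisms of the real vector space \(V \otimes_k k_{v_0}\) and fix a euclidean norm. Put \(d = \dim_\R (V_1 \otimes_k k_{v_0})\) and
\[ \gap(\gamma) = \sigma_d(\gamma) / \sigma_{d+1}(\gamma), \]
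where \(\sigma_1 \ge \sigma_2 \ge \cdots\) are the singular values. An edge path in \(Y\) is a \emph{geodesic} if it is shortest in its homotopy class relative to the end points.

\begin{proposition} \label{prop:gap}
There are constants \(K, c > 0\), independent of the realization, such that every geodesic \(\gamma\) contained in some \(Y_\mathfrak{c}\) satisfies
\begin{equation} \label{eq:gap} \gap(\hol(\gamma)) \ge K^{-1} e^{c|\gamma|}. \end{equation}
\end{proposition}

\begin{proof}
Let \(w \in W\) be the color word of the image of \(\gamma\) in \(Y'_\mathfrak{c}\). By Proposition~\ref{prop:models}, this image is homotopic to a path of length \(|w|\), the word length in \(W\). Mapping that path back to \(Y_\mathfrak{c}\) shows that \(|\gamma| \le K_1(|w| + 1)\) for a constant \(K_1\).

The twists of the collapsed cylinders centralize all sheets of the cluster, and their product around a corner is \(1\). A crossing with twist \(\rho(r_i)\) in the corner of a tie becomes a rung of color \(r_i\). Therefore \(\hol(\gamma) = z \rho(w)\), where \(z\) lies in a finite set that depends only on \(\mathfrak{c}\).

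The roots of the colors of \(\mathfrak{c}\) span a nondegenerate subspace. On its tensor product with \(V_1\), the map \(\rho\) is a sum of \(d\) copies of the reflection representation \(\rho_0\) whose Cartan matrix is the corresponding principal submatrix of \(\mathsf{A}\). On the orthogonal complement, it is trivial. We now use the theorem of Douba, Fl\'echelles, Weisman, and Zhu~\cite{DFWZ}. It says that if all principal minors of the Cartan matrix are nonzero, then the reflection representation of a right-angled Coxeter group is \(1\)-Anosov on every hyperbolic quasiconvex subgroup. This means that \(\sigma_1/\sigma_2\) grows exponentially in the word length. By Proposition~\ref{prop:models}, the theorem applies to \(\pi_1 X'_\mathfrak{c}\). The element \(w\) labels a path in the compact complex \(X'_\mathfrak{c}\), so it differs from an element of this subgroup by bounded factors on both sides. Hence \(\sigma_1/\sigma_2\) and \(\sigma_1\) of \(\rho_0(w)\) grow exponentially in \(|w|\), and so does \(\gap(z\rho(w))\). As there are only finitely many clusters, the proposition follows.
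\end{proof}

The last ingredient is a local-to-global principle of Kapovich, Leeb, and Porti. \emph{Given a finite symmetric set of matrices with determinant \(\pm 1\) and constants \(K, c > 0\), there are \(R, K', c' > 0\) with the following property. If all subwords of length at most \(R\) of a word in these matrices, and their inverses, satisfy~\eqref{eq:gap}, then the whole word satisfies~\eqref{eq:gap} with constants \(K', c'\).} Indeed, in the symmetric space, the subwords are uniformly regular quasigeodesics. By the Morse lemma~\cite{KLP1}, they are Morse quasigeodesics with constants independent of \(R\). By~\cite{KLP2}, a path that is Morse at a sufficiently large scale is globally Morse, and hence uniformly regular and undistorted.

\begin{proof}[Proof of Theorem~\ref{thm:unitary}]
We apply this principle to the holonomies of the edges of \(X\) and the constants of Proposition~\ref{prop:gap}. For the resulting \(R\), we choose the realization as in Proposition~\ref{prop:deep}. Subpaths and reverses of geodesics are geodesics. So every geodesic \(\gamma\) in \(Y\) satisfies
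\[ \gap(\hol(\gamma)) \ge K'^{-1} e^{c'|\gamma|}. \]
Since \(Y\) is locally finite, it follows that \(\gap\) is a proper function on \(\Delta\). But the largest eigenvalue of the semisimple element \(u\) has multiplicity \(2d\), so \(\gap\) is bounded on the infinite group \(\langle u \rangle\). Hence \(\Delta\) has infinite index in \(\Gamma\). By Proposition~\ref{prop:y}, it is a finitely generated Grothendieck subgroup.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:cases}} \label{section:main}

We take \(r_0 > 8\), which excludes the exceptional types and triality. By the classification of classical groups over number fields~\cite[Section~2.3]{PR}, the group \(\mathbf{G}\) is isogenous to the special unitary group of a space \(V\) over an algebra \(E\) as in the introduction. For \(\mathbf{SL}_n\), we take \(E = k \times k\). Let \(V_1\) be a symplectic plane if the form is alternating, and let it have rank one over \(E\) otherwise. We have to embed \(V_1 \otimes \Lambda^m\) in \(V\) for some standard lattice \(\Lambda\).

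In case~\ref{item:isotropic}, we take \(\Lambda\) as in (a). Then \(V_1 \otimes \Lambda^m\) is hyperbolic of bounded rank, so it embeds in \(V\) if \(r_0\) is large. This case includes \(\mathbf{SL}_n\) and the alternating forms.

In case~\ref{item:real}, let \(v_0 = v\) and choose \(\xi \in k\) that is negative at \(v_0\) and positive at the other real places. The form of the root lattice \(E_8\) is hyperbolic at all finite places. Hence so is the sum of \(t\) copies of \(E_8 \otimes \langle 1, \xi \rangle\), and a maximal lattice \(\Lambda\) in it is standard as in (b). By weak approximation, we can choose \(V_1\) so that at each real place where \(V\) has a signature, \(V_1\) is definite of the sign that occurs most often in \(V\). If \(r_0\) is large, then \(V_1 \otimes \Lambda^m\) embeds in \(V\) at all real places, with a complement of large rank. At \(v_0\), this holds because the real rank is large, and at the other real places it holds by the choice of signs. At finite places, anisotropic forms have bounded rank, so there is no obstruction either. Spaces of rank at least five satisfy the Hasse principle for isotropy~\cite[Chapter~10]{Scharlau}. Splitting off hyperbolic planes from \(V \perp -(V_1 \otimes \Lambda^m)\) and using Witt cancellation, we obtain a global embedding.

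Now Theorem~\ref{thm:unitary} provides a group \(\Gamma\) with a finitely generated Grothendieck subgroup \(\Delta\) of infinite index. For every finite index subgroup \(\Gamma_0 \le \Gamma\), the intersection \(\Delta \cap \Gamma_0\) is a finitely generated Grothendieck subgroup of infinite index in \(\Gamma_0\). Every arithmetic subgroup of \(\mathbf{G}\) has a finite index subgroup isomorphic to some such \(\Gamma_0\). This proves the first assertion of Theorem~\ref{thm:main}.

For the second, note that \(\Delta\) is finitely generated and residually finite with \(\widehat{\Delta} \cong \widehat{\Gamma}\). If \(\Delta\) were abstractly commensurable with \(\Gamma\), some \(\Gamma_0\) would embed in \(\Gamma\) with image of infinite index. But by Margulis superrigidity~\cite{Margulis}, such an embedding virtually comes from an isogeny, so its image is arithmetic. This contradiction completes the proof of Theorem~\ref{thm:main}.

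\medskip
The first statement of Theorem~\ref{thm:cases} is case~\ref{item:isotropic} for split groups. For the second, Margulis arithmeticity shows that the lattice is commensurable with an arithmetic subgroup of a group \(\mathbf{G}\) of the same type as in case~\ref{item:real}.

\medskip
To conclude, we comment on the examples in the introduction. For \(\operatorname{Sp}_{2n}(\Ok)\) and \(\operatorname{SL}_n(\Ok)\), the standard lattice already has the form required in Theorem~\ref{thm:unitary}, with \(\Lambda\) as in (a). So these groups themselves have finitely generated Grothendieck subgroups of infinite index. The quadratic form over \(\Z[\sqrt{2}]\) has signature \((n,n)\) at one real place and is definite at the other. Hence it defines a cocompact lattice, and case~\ref{item:real} applies.

\providecommand{\citelist}[1]{#1}
\begin{thebibliography}{99}

\bibitem{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves, and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

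\bibitem{BL} H.~Bass and A.~Lubotzky, \emph{Nonarithmetic superrigid groups: counterexamples to Platonov's conjecture}, Ann. of Math. \textbf{151} (2000), 1151--1173.

\bibitem{BK} A.~Baumann and H.~Kammeyer, \emph{Congruence rigidity of algebraic groups}, arXiv:2605.03107.

\bibitem{Bridson} M.\,R.~Bridson, \emph{The homology of groups, profinite completions, and echoes of Gilbert Baumslag}, in: Elementary theory of groups and group rings, and related topics, De Gruyter, 2020.

\bibitem{BG} M.\,R.~Bridson and F.\,J.~Grunewald, \emph{Grothendieck's problems concerning profinite completions and representations of groups}, Ann. of Math. \textbf{160} (2004), 359--373.

\bibitem{BH} M.\,R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{DFWZ} S.~Douba, B.~Fl\'echelles, T.~Weisman, and F.~Zhu, \emph{Cubulated hyperbolic groups admit Anosov representations}, arXiv:2309.03695.

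\bibitem{Genevois} A.~Genevois, \emph{Hyperbolicities in CAT(0) cube complexes}, Enseign. Math. \textbf{65} (2019), 33--100.

\bibitem{HW} F.~Haglund and D.\,T.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem{Higman} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A \textbf{262} (1961), 455--475.

\bibitem{Hsia} J.\,S.~Hsia, \emph{Representations by spinor genera}, Pacific J. Math. \textbf{63} (1976), 147--152.

\bibitem{KS} H.~Kammeyer and R.~Spitler, \emph{Galois cohomology and profinitely solitary Chevalley groups}, arXiv:2301.11103.

\bibitem{KLP1} M.~Kapovich, B.~Leeb, and J.~Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and euclidean buildings}, Geom. Topol. \textbf{22} (2018), 3827--3923.

\bibitem{KLP2} M.~Kapovich, B.~Leeb, and J.~Porti, \emph{Morse actions of discrete groups on symmetric spaces}, arXiv:1403.7671.

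\bibitem{Margulis} G.\,A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Minasyan} A.~Minasyan, \emph{Separable subsets of GFERF negatively curved groups}, J. Algebra \textbf{304} (2006), 1090--1100.

\bibitem{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{PT} V.\,P.~Platonov and O.\,I.~Tavgen', \emph{Grothendieck's problem on profinite completions and representations of groups}, K-Theory \textbf{4} (1990), 89--101.

\bibitem{RWW} O.~Randal-Williams and N.~Wahl, \emph{Homological stability for automorphism groups}, Adv. Math. \textbf{318} (2017), 534--626.

\bibitem{Scharlau} W.~Scharlau, \emph{Quadratic and Hermitian forms}, Springer, 1985.

\bibitem{Spitler} R.~Spitler, \emph{Profinite completions and representations of finitely generated groups}, Ph.D. thesis, Purdue University, 2019.

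\bibitem{WB} A.\,Y.~Weiss Behar, \emph{Profinite non-rigidity of arithmetic groups}, Groups Geom. Dyn. \textbf{20} (2026), 257--269.

\bibitem{Wise} D.\,T.~Wise, \emph{Incoherent negatively curved groups}, Proc. Amer. Math. Soc. \textbf{126} (1998), 957--964.

\end{thebibliography}

\end{document}
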